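\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
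\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\HH}{\mathrm{H}}

\title{The infinite fern for semisimple groups over any totally real field.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\pagestyle{plain}

\begin{abstract}
Let $G$ be a simple adjoint group and let $\rb$ be an odd $G$-valued mod $p$ Galois representation of a totally real field $F$, with large image and $p>2(\dim G+1)$. We prove that the Zariski closure of the generic crystalline points in the deformation space of $\rb$ is a union of irreducible components. Nothing is assumed about the decomposition of $p$ in $F$, the restrictions of $\rb$ to decomposition groups, or any Selmer group. The proof has two parts. The first is an infinite fern for arbitrary analytic families of local Galois representations, in which the crystalline points need only be isolated. The second is a finiteness theorem for crystalline deformation rings of arbitrary weight, which rests on the normality of affine Schubert varieties.
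\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}
\subsection{Background.}
Let $F$ be a totally real field and $S$ a finite set of places containing those above $p$ and $\infty$. Let $G$ be a split simple adjoint group with Borel subgroup $B$ and Lie algebra $\fg$. Consider a continuous representation $\rb:G_{F,S}\to G(\F)$, where $\F$ is a finite field of characteristic $p$. It is called \emph{odd} if $\dim\fg^{\rb(c)}=\dim G/B$ for every complex conjugation $c$. Our standing global hypothesis is
\begin{itemize}
\item[(I)] $p>2(\dim G+1)$, and $\Ad\,\rb$ is absolutely irreducible on $G_{F(\zeta_p)}$.
\end{itemize}
Then $\rb$ has a universal deformation ring $R_{\rb}$, with rigid generic fibre $\cX_{\rb}$. Let $\cX_{\rb,\mathrm{cris}}$ be the set of points which, at each place above $p$, are crystalline with regular Hodge--Tate cocharacters and generic Frobenius. Genericity is a finite list of inequalities, given in Definition \ref{generic}. Let $\overline{\cX}_{\rb,\mathrm{cris}}$ be the Zariski closure of this set. Our main result, proved in \S5, is the following.

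\begin{thm}\label{main}
Let $\rb$ be odd and satisfy $\mathrm{(I)}$.
\begin{itemize}
\item[(1)] $\overline{\cX}_{\rb,\mathrm{cris}}$ is a union of irreducible components of $\cX_{\rb}$, each of dimension $[F:\Q]\dim B$.
\end{itemize}
Suppose also that $p$ exceeds a constant $p_0$ depending only on $G$.
\begin{itemize}
\item[(2)] This union is non-empty if and only if, for each $v|p$, $\rb|_{G_{F_v}}$ has a crystalline lift with regular Hodge--Tate cocharacters.
\item[(3)] If it is non-empty and $\HH^2(G_{F_v},\Ad\,\rb)=0$ for each $v|p$, then $\overline{\cX}_{\rb,\mathrm{cris}}=\cX_{\rb}$.
\end{itemize}
\end{thm}

The first result of this kind is the infinite fern of Gouv\^ea and Mazur \cite{GM98} for $\GL_2$ over $\Q$, extended by B\"ockle \cite{Bo01}. Its local analogue is due to Colmez \cite{Co08}, Kisin \cite{Ki10}, Chenevier \cite{Ch13} and, for $\GL_d$ over any $p$-adic field, Nakamura \cite{Na11}. See \cite{BIP23} for the complete result for $\GL_d$, and \cite{Ao24} for $\mathrm{GSp}_{2n}$. For general $G$ even the local statement is posed as a conjecture in \cite{CMQ26}.

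Globally, higher rank has been treated for unitary groups by Chenevier \cite{Ch11}, Allen \cite{Al19}, Hellmann--Margerin--Schraen \cite{HMS22} and Hernandez--Schraen \cite{HS22}. Their ferns are made of automorphic eigenvarieties. They also rely on the vanishing of adjoint Selmer groups at automorphic points, as in \cite{NT23}. For a group such as $E_8$ no Galois representations are known on the eigenvarieties, and Selmer vanishing is open. The geometric lifts of \cite{FKP21} exist for general $G$, but only after $S$ has been enlarged.

We do not prove that our points are automorphic, or that their adjoint Selmer groups vanish. When some local $\HH^2$ is non-zero, we do not know whether every component contains a crystalline point.

\subsection{Overview}
In \S2 we collect facts about families of $G$-valued representations. In \S3 we prove a purely local theorem, for any split adjoint semisimple $G$ and any $p$. Let $K_1,\dots,K_m$ be $p$-adic fields and let $\cP$ be the disjoint union of their sets of embeddings into $\overline{\Q}_p$. Let $\fX$ be the product of the rigid lifting spaces of some representations $G_{K_i}\to G(\F)$.

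\begin{thm}\label{local}
Let $Z$ be an irreducible rigid space with $\dim Z\geqq|\cP|\dim B$, and let $Z\to\fX$ be a morphism. Assume that
\begin{itemize}
\item[(R)] each generic point of $Z$ is isolated among the de Rham points of $Z$ with the same Hodge--Tate cocharacters.
\end{itemize}
If $Z$ has one generic point, then the generic crystalline points are Zariski dense in $Z$, and $\dim Z=|\cP|\dim B$.
\end{thm}

Here and below, ``generic'' always refers to Definition \ref{generic}. Condition (R) is set-theoretic, so the crystalline points may occur with any multiplicity. Nothing is asked of their Hodge filtrations.

In \cite{Ch11} and \cite{Na11}, one shows that the tangent spaces of all the leaves through a single point span. This needs transversality, and it needs control of many refinements at the same point. We use only simple reflections of a refinement, and we allow the point to move. Suppose that the closure of the crystalline points is too small. Then its tangent spaces are annihilated by non-zero elements of the nilpotent radical. The height of such elements is semicontinuous along a leaf, and a suitable simple reflection lowers it. This cannot continue for ever (Theorem \ref{descent}).

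The reflected refinement may be critical. In that case we show that the old leaf, with its characters reordered, is itself a leaf. Condition (R) on the reordered leaf then produces the new leaf which we need (Proposition \ref{reflection}). We work with one embedding at a time, and combine the embeddings by intersection theory. The leaves lie in a finite slope subspace modelled on those of \cite{Ki03}, \cite{BeCh09} and \cite{Na11}.

In \S4 we verify (R) in the global situation. Oddness is not needed for this.

\begin{thm}\label{finite}
Let $\rb$ satisfy $\mathrm{(I)}$. For each $v|p$ fix a finite extension $L_v/F_v$ and a Hodge type for $\Ad\,\rb|_{G_{L_v}}$. Then the quotient of $R_{\rb}$ cut out by the corresponding crystalline lifting rings is finite over $\mathbb{Z}_p$.
\end{thm}

Passing to the adjoint representation in order to use potential automorphy is an idea from \cite{Ca12} and \cite{AC14}. Here the adjoint representation has irregular weights in general, and it need not be ordinary. We show that, after a base change, every crystalline curve in characteristic $p$ nevertheless lies on a potentially diagonalizable component of regular weight (Proposition \ref{PD}). The proof uses the Emerton--Gee stack, which serves a related purpose for $\GL_2$ in \cite{EGPZ26}. In \S5 we deduce Theorem \ref{main}. The lifts in (2) and (3) come from finiteness, as in \cite{KW09} and \cite{Al19}.

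\subsection*{Notation.}
The coefficient field $E$ is finite over $\Q_p$, with integers $\cO$ and residue field $\F$. We enlarge it without comment. The cyclotomic character $\chi_p$ has Hodge--Tate weight $1$.

Fix a split maximal torus $T\subseteq B$. Let $W$ be the Weyl group, let $\ft\subseteq\fb$ be the Lie algebras, and let $\fn$ be the nilpotent radical of $\fb$. Put $r:=\dim T$ and $b:=\dim B$. For a Borel subgroup $B'$, let $\fg_{\geqq j}(B')$ be the sum of the weight spaces of height at least $j$ with respect to $B'$. This does not depend on the choice of a maximal torus in $B'$. Orthogonal complements are taken for the Killing form. The irreducible representation of highest weight $\lambda$ is $V_\lambda$.

For a $p$-adic field $K$, let $\pi$ be a uniformizer and $q$ the order of the residue field. For an embedding $\tau$ and a cocharacter $k$ of $T$, we write $\tau^k:=k\circ\tau$. For a $T$-valued character $\delta$ we write $\delta_\lambda:=\lambda\circ\delta$.

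\section{Review of families of $G$-valued representations}

\subsection{review of $(\varphi,\Gamma)$-modules}
We use $(\varphi,\Gamma)$-modules over the Robba ring $\cR$ of $K$, with affinoid coefficients, as in \cite{KPX14}. A character $\eta$ of $K^\times$ gives a module $\cR(\eta)$ of rank one. Up to a unit $t=\prod_\tau t_\tau$, and $t_\tau\cR\cong\cR(\tau)$. For a $G$-valued representation $\rho$ and an algebraic representation $V$, let $V(\rho)$ be the $(\varphi,\Gamma)$-module of $V\circ\rho$. We need the following standard facts.

\begin{itemize}
\item[(A)] The cohomology of a family $D$ is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[\S4.4]{KPX14}.

\item[(B)] On modules with integral $\tau$-weights there is a tensor functor $\mathbf{D}_{\mathrm{pdR},\tau}$ to filtered vector spaces with a nilpotent endomorphism. This endomorphism vanishes exactly when the module is $\tau$-de Rham (\cite{Fo04}, \cite[\S3]{BHS19}).

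Let $\eta=\theta\prod\tau^{a_\tau}$ with $\theta$ smooth. A non-zero $v\in\HH^0(D(\eta^{-1}))$ gives a non-zero vector in $\Fil^{-a_\tau}\mathbf{D}_{\mathrm{pdR},\tau}(D)$, killed by the endomorphism. Moreover $t_\tau^j$ divides $v$ if and only if this vector lies in $\Fil^{j-a_\tau}$. If $D$ is potentially crystalline, then $\HH^0(D(\eta^{-1}))$ is the space of $\theta$-eigenvectors of its Weil--Deligne representation which lie in $\Fil^{-a_\tau}$ for every $\tau$ \cite{Be08}.

\item[(C)] In a family, the modules $\mathbf{D}^+_{\mathrm{dif},\tau}/t^j$ are finite projective over the base. Hence divisibility of a section of $\HH^0$ by $t_\tau^j$ is a Zariski closed condition.

The condition of being $\tau$-de Rham with weights in $[-h,h]$ also defines a closed subspace. Indeed, once the Sen weights are fixed, it says that $\prod_{|j|\leqq2h}(\nabla-j)$ kills $t^{-h}\mathbf{D}^+_{\mathrm{dif},\tau}/t^{h+1}\mathbf{D}^+_{\mathrm{dif},\tau}$. In a reduced family of de Rham representations, the Weil--Deligne representation varies analytically and the inertial type is locally constant \cite{BC08}.

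\item[(D)] For de Rham $D$, the dual exponential maps
$$\nu_\tau:\HH^1(D)\to\Fil^0\mathbf{D}_{\mathrm{dR},\tau}(D)$$
are functorial. We normalize them by $\nu_\tau(\log\chi_p)=1$. A class is $\tau$-de Rham if and only if $\nu_\tau$ kills it. Along a deformation $\xi\in\HH^1(\mathrm{End}\,D)$, the derivative of a simple $\tau$-weight is the scalar by which $\nu_\tau(\xi)$ acts on the corresponding graded piece.

Suppose that $D$ is crystalline with all weights $\leqq0$, and that none of $1,|\cdot|^{\pm1}$ occurs in its Weil--Deligne representation. Then $\HH^1_g(D)=0$, so $\bigoplus_\tau\nu_\tau$ is injective \cite[\S2]{Na09}.
\end{itemize}

\subsection{generic points and their refinements}
For $j\geqq1$, let $\lambda_j$ be the sum of the roots of height at least $j$. It is dominant, and $\lambda_1$ is regular. Fix a finite set $\Lambda$ of dominant weights which contains all the $\lambda_j$ and generates the monoid of dominant weights. Let $M$ be the set of non-zero differences of weights of
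$$\wedge^\bullet\fg\ \oplus\bigoplus_{\lambda,\mu\in\Lambda\cup\{0\}}V_\lambda\otimes V_\mu.$$
It is finite and $W$-stable, and it contains the roots.

\begin{defn}\label{generic}
A smooth character $\theta:K^\times\to T(E)$ is \emph{generic} if it is tamely ramified and $\mu\circ\theta\neq1,|\cdot|^{\pm1}$ for all $\mu\in M$. A representation $\rho:G_K\to G(E)$ is \emph{generic} if it is potentially crystalline with regular Hodge--Tate cocharacters, and its Weil--Deligne representation is conjugate to a generic character. A point of $\fX$, or of a space mapping to $\fX$, is generic if each of its $m$ representations is generic.
\end{defn}

Let $\rho$ be generic, with dominant Hodge--Tate cocharacters $k_\tau$. Its Weil--Deligne representation lies in a unique maximal torus. A \emph{refinement} is a Borel subgroup $B'$ containing this torus. It identifies the torus with $T$, and so determines a character $\theta$. The \emph{parameter} of $B'$ is $\theta\prod_\tau\tau^{k_\tau}$. For a simple reflection $s$, we write $sB'$ for the refinement adjacent to $B'$ of type $s$.

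We call $B'$ \emph{non-critical at $\tau$} if it is opposite to the Borel subgroup stabilizing the Hodge filtration at $\tau$. For any single $\tau$ such a refinement exists, because the $W$-translates of the big cell cover the flag variety.

\begin{prop}\label{review}
Let $\fX_K$ be the rigid lifting space of a representation $G_K\to G(\F)$, and put $d:=[K:\Q_p]$.
\begin{itemize}
\item[(1)] $\fX_K$ is smooth of dimension $(d+1)\dim G$ at generic points.
\item[(2)] The potentially crystalline lifts with given inertial type and regular Hodge--Tate cocharacters form a smooth closed subspace of dimension $(d+1)\dim G-db$. It comes from a reduced $\cO$-flat quotient of the lifting ring. On it the Weil representation and the Hodge flags deform freely and independently.
\item[(3)] Let $\rho$ be generic, and let $\delta$ be the parameter of a refinement which is non-critical at every embedding. Then $\rho$ is trianguline with parameter $\delta$. Near $(\rho,\delta)$, the pairs consisting of a trianguline lift and its parameter form a smooth space of dimension $\dim G+db$, which is smooth over the space of characters.
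\end{itemize}
\end{prop}
\begin{proof}
At a generic point $\HH^2(G_K,\fg)=0$, which gives (1). For (2) see \cite[\S3]{BG19}. For (3) see \cite[Theorem B]{CMQ26}, whose regularity conditions follow from genericity.
\end{proof}

By (C), the de Rham points near a generic point, with the same Hodge--Tate cocharacters, are generic of the same inertial type.

\section{Construction of the infinite fern}
Throughout this section, $Z\to\fX$ satisfies the hypotheses of Theorem \ref{local}. Until the last proof of the section, we fix $\sigma\in\cP$ and regular dominant cocharacters $k_\tau$ for all $\tau\in\cP\setminus\{\sigma\}$. Let $K$ be the field $K_i$ on which $\sigma$ is defined, and let $\rho$ be the family of representations of $G_K$. Products over $\tau\neq\sigma$ run over embeddings of $K$.

\subsection{finite slope subspace}
Let $Z^\sigma\subseteq Z$ be the closed subspace where the family is $\tau$-de Rham with cocharacter $k_\tau$ for every $\tau\in\cP\setminus\{\sigma\}$. Let $\cT$ be the space of characters $\delta:K^\times\to T$ whose $\tau$-weight is $k_\tau$ for $\tau\neq\sigma$. Let $\cW$ be the space of their restrictions to $\cO_K^\times$. The $\sigma$-weight $k(\delta)$ defines an \'etale map $\cW\to\ft$, so $\dim\cW=r$.

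Let $\Omega\subseteq Z^\sigma\times\cT$ be the Zariski open set of points at which, for all $\lambda,\mu\in\Lambda$,
$$\dim\HH^0\bigl(V_\lambda(\rho)(\delta_\lambda^{-1})\bigr)\leqq1,\qquad
\HH^0\bigl(((V_\lambda\otimes V_\mu)/V_{\lambda+\mu})(\rho)(\delta_{\lambda+\mu}^{-1})\bigr)=0.$$
Define a closed subspace $\cE\subseteq\Omega$ by the following conditions for each $\lambda\in\Lambda$.
\begin{itemize}
\item[(i)] $\HH^0(V_\lambda(\rho)(\delta_\lambda^{-1}))$ is locally free of rank one, compatibly with base change.
\item[(ii)] The $\sigma$-part of Sen's polynomial of $V_\lambda(\rho)$ is the characteristic polynomial of $k(\delta)$ on $V_\lambda$.
\end{itemize}
To see that (i) is a closed condition, work near a point where $\HH^0\neq0$. By (A) the cohomology is computed by a complex $P^0\to P^1\to P^2$ with $P^0$ of rank one, and (i) is the vanishing of the first differential. We write $v_\lambda$ for a local generator in (i).

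Let $x\in Z^\sigma$ be generic and let $B'$ be a refinement of $\rho_x$. By (B), $x$ and the parameter of $B'$ define a point of $\cE$, which we denote by $(x,B')$. We call it \emph{classical} if $B'$ is non-critical at $\sigma$.

\begin{lemma}\label{position}
Let $y=(z,\delta)\in\cE$. Suppose that $\delta=\theta\sigma^k\prod_{\tau\neq\sigma}\tau^{k_\tau}$ with $\theta$ smooth and $k$ a regular dominant cocharacter. Then there is $w=w(y)\in W$ such that each $v_\lambda$ is exactly divisible by $t_\sigma^{\langle\lambda-w\lambda,k\rangle}$.

If $w=1$, then $\rho_z$ is de Rham. If moreover $\theta$ is generic, then $\rho_z$ is generic and $\delta$ is the parameter of a refinement which is non-critical at $\sigma$.
\end{lemma}
\begin{proof}
Trivialize the fibre functor $V\mapsto\mathbf{D}_{\mathrm{pdR},\sigma}(V(\rho_z))$. By (ii) its filtration has type $k$. Hence the stabilizer of the filtration is a Borel subgroup $B_H$, and the nilpotent endomorphism is an element $\nu\in\fb_H$.

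By the definition of $\Omega$, the vectors $v_\lambda\in V_\lambda$ satisfy $v_\lambda\otimes v_\mu\in V_{\lambda+\mu}$. These are Kostant's quadratic equations, so the $v_\lambda$ are highest weight vectors for a unique Borel subgroup $B_y$. Change the trivialization so that $B_H$ is the Borel subgroup containing $T$ and opposite to $B$, and $B_y=wBw^{-1}$. Then $v_\lambda$ has weight $w\lambda$, and the first assertion follows from (B).

The element $\nu$ kills every $v_\lambda$, so it lies in the nilpotent radical of $\fb_y$. If $w=1$ this forces $\nu=0$. As $z\in Z^\sigma$, the representation $\rho_z$ is then de Rham. Its Weil--Deligne representation preserves the lines spanned by the $v_\lambda$, so it takes values in a Borel subgroup, with torus part $\theta$. If $\theta$ is generic, this Weil representation is conjugate to $\theta$ and the monodromy is zero.
\end{proof}

The same argument shows that a trianguline representation is $\tau$-de Rham if the $\tau$-weight of its parameter is a regular dominant cocharacter.

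\begin{lemma}\label{dimension}
At every point $(x,B')$, the dimension of $\cE$ is at least $r+\dim Z-|\cP|b$.
\end{lemma}
\begin{proof}
First construct $\cE$ with $\fX$ in place of $Z$, and call it $\cE(\fX)$. We claim that its dimension at $(x,B')$ is at least $\dim_x\fX-|\cP|b+r$. Local dimension is upper semicontinuous. So by Proposition \ref{review} (2) we may assume that $B'$ is non-critical at every embedding of $K$.

In the space of Proposition \ref{review} (3), the part over $\cT$ has dimension
$$\dim G+db-(d-1)r=(d+1)\dim G-db+r.$$
Take its product with the potentially crystalline spaces for the other fields. Near $(x,B')$ this product lies in $\cE(\fX)$, which proves the claim.

Now $\cE=Z\times_{\fX}\cE(\fX)$. Since $\fX$ is smooth at $x$, this is locally cut out of $Z\times\cE(\fX)$ by $\dim_x\fX$ equations.
\end{proof}

\subsection{leaves}
We say that a point of $\cE$ is \emph{isolated} if it is isolated in its fibre over $\cW$. The non-isolated points form a Zariski closed subset of $\cE$ \cite{Du07}.

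\begin{defn}
A \emph{leaf} is a reduced irreducible affinoid $C$, locally closed in $\cE$, with the following properties. It is finite and surjective over a ball in $\cW$ which contains an algebraic character. For each weight $\mu$, the function $|\delta_\mu(\pi)|$ is constant on $C$. For each of the other $m-1$ fields, the representations are generic, of constant inertial type, on $C$.
\end{defn}

\begin{lemma}\label{leaves}
\begin{itemize}
\item[(1)] Classical points are isolated.
\item[(2)] If $(x,B')$ is isolated, then each of its neighborhoods contains a leaf through it.
\item[(3)] In any leaf, the classical points $(x,B')$ with $\rho_x$ crystalline are Zariski dense.
\end{itemize}
\end{lemma}
\begin{proof}
(1) By (C), the points $y$ of the fibre near a classical point $(x,B')$ have $w(y)=1$. They are de Rham by Lemma \ref{position}, so they lie over $x$ by (R). By (B), only finitely many points of the fibre lie over $x$.

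(2) Arbitrarily small affinoid neighborhoods of an isolated point are finite over balls in $\cW$. By Lemma \ref{dimension}, some irreducible component through the point has dimension $r$, and so surjects onto the ball. The ball contains algebraic characters, because every tame character of $\cO_K^\times$ is a limit of integral powers of $\sigma$. The remaining conditions hold after shrinking.

(3) If $t_\sigma$ divides $v_{\lambda_1}$ at a point, then $\langle\lambda_1,k(\delta)\rangle-j$ is a Sen weight of $V_{\lambda_1}(\rho)$ for some integer $j>0$. By (ii), $k(\delta)$ then lies on one of countably many affine hyperplanes. These do not cover the ball. By (C), such points therefore form a proper Zariski closed subset of $C$.

Consider the points where $\delta|_{\cO_K^\times}$ is algebraic, with $\sigma$-weight $k$. There $\theta$ is unramified, and the valuation of $\mu(\theta(\pi))$ is a non-constant affine function of $k$ for each $\mu\in M$. So $\theta$ is generic when $k$ avoids finitely many affine hyperplanes. The regular dominant algebraic characters avoiding them are Zariski dense in the ball, and hence their preimage is Zariski dense in $C$. Now apply Lemma \ref{position}.
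\end{proof}

The next proposition allows us to turn onto a new leaf even when the new refinement is critical.

\begin{prop}\label{reflection}
Let $C$ be a leaf and $s$ a simple reflection. The classical points $(x,B')\in C$ for which $(x,sB')$ is not isolated are not Zariski dense in $C$.
\end{prop}
\begin{proof}
Define an automorphism of $Z^\sigma\times\cT$ by
$$\iota(z,\delta):=\Bigl(z,\ s(\delta)\prod_{\tau\neq\sigma}\tau^{k_\tau-sk_\tau}\Bigr).$$
Let $(x,B')$ be a classical point of $\sigma$-weight $k$ such that $(x,sB')$ is not isolated. We claim that $\iota(x,B')$ is a non-isolated point of $\cE$.

Take a small curve through $(x,sB')$ inside its fibre. Since $B'$ is non-critical, $w(x,sB')$ is $1$ or $s$. For each fundamental weight fixed by $s$, the set $\Lambda$ contains a positive multiple $\lambda$ of it. For these $\lambda$, the section $v_\lambda$ is not divisible by $t_\sigma$ at $(x,sB')$, and so it is not divisible nearby. Hence $w(y)\in\{1,s\}$ along the curve.

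Points with $w(y)=1$ are de Rham. By (R), as in Lemma \ref{leaves} (1), a small enough curve has only finitely many of them. Since divisibility is a closed condition, $w(y)=s$ along the whole curve. Thus each $v_\lambda$ is divisible there by $t_\sigma^{\langle\lambda,k-sk\rangle}$.

Multiplying the parameter by $\sigma^{sk-k}$ therefore moves the curve to another curve in a fibre of $\cE$. It stays in $\Omega$, because the new groups $\HH^0$ embed into the old ones. The new curve passes through $\iota(x,B')$, which proves the claim.

Suppose that such points are Zariski dense in $C$. Then $\iota$ maps all of $C\cap\iota^{-1}(\Omega)$ into the closed set of non-isolated points of $\cE$. Take a small leaf $C'\subseteq C\cap\iota^{-1}(\Omega)$ through one of these classical points. Then $\iota(C')$ is a leaf without isolated points. This contradicts Lemma \ref{leaves} (1) and (3).
\end{proof}

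\subsection{tangent spaces along a leaf}
Let $\Sigma$ be the set of generic crystalline points of $Z^\sigma$, and let $\overline\Sigma$ be its reduced Zariski closure. Fix an irreducible component of $\overline\Sigma$, and let $Y$ be its intersection with the smooth locus of $\overline\Sigma$. Then $Y\cap\Sigma$ is non-empty.

For $x\in Y\cap\Sigma$, trivialize the functor $\mathbf{D}_{\mathrm{dR},\sigma}$ and let $\fb_H$ be the Hodge Borel subalgebra, with nilpotent radical $\fn_H$. A vector $\xi\in T_xY$ gives a class in $\HH^1(\fg(\rho_x))$, which we also call $\xi$. Since $Y\subseteq Z^\sigma$, we have $\nu_\tau(\xi)=0$ for $\tau\neq\sigma$. Put
$$\fs_x:=\nu_\sigma(T_xY)\subseteq\fb_H,\qquad e_j(x,B'):=\dim\bigl(\fs_x^\perp\cap\fg_{\geqq j}(B')\bigr)\quad(j\geqq1).$$

For a refinement $B'$, let $\fa(B')$ be the space of $X\in\fb'\cap\fb_H$ which, for each $\lambda\in\Lambda$, act by the same scalar on $v_\lambda$ and on the line $V_\lambda/\fn_HV_\lambda$. If $w(x,B')=1$, this is the Cartan subalgebra $\fb'\cap\fb_H$. If $w(x,B')$ is the reflection in a simple root $\alpha$, then in the coordinates of Lemma \ref{position} we have
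$$\fb'\cap\fb_H=\ft\oplus\fg_{-\alpha},\qquad\fa(B')=\ker\alpha\oplus\fg_{-\alpha}.$$
In both cases $\dim\fa(B')=r$. The extra linear condition at a critical point is the one exploited in \cite{Ber20} and \cite{BHS17}.

Call a classical point $(y,B_y)$ \emph{good} if $y\in Y\cap\Sigma$, if $\fa(B_y)\subseteq\fs_y$, and if $(y,sB_y)$ is isolated for every simple reflection $s$.

\begin{prop}\label{move}
Let $x\in Y\cap\Sigma$. Suppose that $(x,B')$ is isolated and that $w(x,B')$ has length at most one. Then there is a good point $(y,B_y)$ such that
\begin{itemize}
\item[(1)] $\dim\fs_y\geqq\dim(\fs_x+\fa(B'))$,
\item[(2)] $e_j(y,B_y)\leqq e_j(x,B')$ for all $j\geqq1$.
\end{itemize}
\end{prop}
\begin{proof}
Take a small leaf $C$ through $(x,B')$. By Lemma \ref{leaves} (3) it maps to $\overline\Sigma$, and hence to $Y$. So $C$ lies in $\widetilde Y:=Y\times_{Z^\sigma}\cE$. We shall show that any crystalline classical point $(y,B_y)$ of $C$ outside a proper Zariski closed subset has the required properties. We may assume that $C\to\cW$ is \'etale at this point. By Proposition \ref{reflection} we may assume that every $(y,sB_y)$ is isolated.

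\emph{The tangent spaces of $\widetilde Y$.} A tangent vector at $(x,B')$ is a pair $(\xi,\psi)$, where $\xi\in T_xY$ and $\psi:K^\times\to\ft$ is the derivative of $\delta$. Let $\dot k\in\ft$ be the $\sigma$-weight of $\psi$. Condition (i) says that $v_\lambda$ deforms, that is,
$$\xi\cdot v_\lambda=\lambda(\psi)v_\lambda\quad\text{in }\HH^1(V_\lambda(\rho_x)(\delta_\lambda^{-1})).$$
Applying $\nu_\sigma$ gives $\nu_\sigma(\xi)v_\lambda=\langle\lambda,\dot k\rangle v_\lambda$. By (ii) and (D), $\nu_\sigma(\xi)$ acts on $V_\lambda/\fn_HV_\lambda$ by the same scalar. Hence $\nu_\sigma(\xi)\in\fa(B')$.

If $\xi=0$, then $\dot k=0$ and $\psi$ is unramified. It then vanishes, because $v_\lambda$ belongs to a simple Frobenius eigenvalue. So $(\xi,\psi)\mapsto\xi$ is injective, and
\begin{align*}
\dim T_{(x,B')}\widetilde Y&\leqq\dim Y-\dim\fs_x+\dim(\fs_x\cap\fa(B'))\\
&=\dim Y+r-\dim(\fs_x+\fa(B')).
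\end{align*}

At $(y,B_y)$, every $\dot k$ is attained by a tangent vector of $C$. The computation above then gives $\fa(B_y)\subseteq\fs_y$, so the point is good. If $\xi\in T_yY$ and $\nu_\sigma(\xi)=0$, then the deformation $\xi$ is de Rham. By genericity it is crystalline and its refinement deforms. Thus $\xi$ lifts to $\widetilde Y$ with $\dot k=0$. It follows that
$$\dim T_{(y,B_y)}\widetilde Y\geqq\dim Y-\dim\fs_y+r.$$
The dimension of the tangent space is upper semicontinuous, so we obtain (1).

\emph{The numbers $e_j$.} Fix $j$ with $\fg_{\geqq j}(B)\neq0$. Put $\fq:=\fg_{\geqq1-j}$ and $l:=\dim\fq$, so that $\fq^\perp=\fg_{\geqq j}$. Inequality (2) says that the image of $\fs_y$ in $\fg/\fq(B_y)$ has dimension at least that of the image of $\fs_x$ in $\fg/\fq(B')$.

The line $\wedge^l\fq(B)$ generates a copy of $V_{\lambda_j}$ in $\wedge^l\fg$. Over $C$, the exterior product with $v_{\lambda_j}$ is a morphism
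$$\fg(\rho)\longrightarrow D:=\prod_{\tau\neq\sigma}t_\tau^{-a}\cdot(\wedge^{l+1}\fg)(\rho)(\delta_{\lambda_j}^{-1}).$$
We choose $a$ so large that the $\tau$-weights of $D$ are negative for $\tau\neq\sigma$. Every weight of $\wedge^{l+1}\fg$ has height smaller than that of $\lambda_j$. By genericity $\HH^0(D_x)=0$, and after shrinking $C$ we have $\HH^0=0$ on all fibres. So the cohomology of $D$ is computed by a complex of vector bundles $P^1\to P^2$. Vector fields on $Y$ give sections of $P^1$. Hence the rank of $T_yY\to\HH^1(D_y)$ is lower semicontinuous on $C$.

At $x$, composing with $\nu_\sigma$ shows that this rank is at least the dimension of the image of $\fs_x$ in $\fg/\fq(B')$.

At $y$, let $Q\subseteq D_y$ be the saturation of the image of $\fg(\rho_y)$. It is crystalline, and its Weil representation is the sum of the $\beta\circ\theta$ over the roots $\beta$ of height at most $-j$. Since $B_y$ is non-critical at $\sigma$, the $\sigma$-weights of $Q$ are the negative integers $\langle\beta,k(\delta)\rangle$. Its other weights are negative by the choice of $a$. By (D), a vector $\xi\in T_yY$ with $\nu_\sigma(\xi)\in\fq(B_y)$ has image zero in $\HH^1(Q)$, and so in $\HH^1(D_y)$. The rank at $y$ is therefore at most the dimension of the image of $\fs_y$ in $\fg/\fq(B_y)$. This proves (2).
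\end{proof}

\subsection{density of the crystalline points}

\begin{thm}\label{descent}
There is a point $x\in Y\cap\Sigma$ with $\fs_x=\fb_H$. In particular, every irreducible component of $\overline\Sigma$ has dimension at least $b$.
\end{thm}
\begin{proof}
Good points exist, by Proposition \ref{move} applied to any classical point over $Y\cap\Sigma$. At a good point $(x,B_x)$, the space $\fs_x$ lies between $\ft_x:=\fb_x\cap\fb_H$ and $\fb_H$. Hence
$$\fs_x^\perp=\fn_H\oplus N_x,\qquad N_x:=\fs_x^\perp\cap\fg_{\geqq1}(B_x),\qquad\dim N_x=b-\dim\fs_x.$$
Let $c$ be the minimum of $\dim N_x$ over all good points, and suppose that $c>0$. For a good point with $\dim N_x=c$, let $h$ be the largest integer with $N_x\subseteq\fg_{\geqq h}(B_x)$. Choose such a point for which $h$ is as small as possible.

Let $s$ be the reflection in a simple root $\alpha$, and apply Proposition \ref{move} to $(x,sB_x)$. By (1) and the minimality of $c$, the resulting good point has $\dim N_y=c$, and $\fa(sB_x)\subseteq\fs_x$.

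Take root spaces with respect to $\ft_x$. The space $\fa(sB_x)$ has dimension $r$ and lies in $\ft_x\oplus\fg_{-\alpha}$. It is not equal to $\ft_x$. Indeed, if the Lie algebra of $sB_x$ contains $\ft_x$, then $sB_x$ is critical and $\fa(sB_x)$ contains $\fg_{-\alpha}$. So in every case $\fg_{-\alpha}\subseteq\fs_x$. Since this holds for all simple $\alpha$, we have $h\geqq2$.

It follows that $\fg_{\geqq h}(sB_x)\subseteq\fg_{\geqq1}(B_x)$. By (2) and the minimality of $h$,
$$\dim\bigl(N_x\cap\fg_{\geqq h}(sB_x)\bigr)=e_h(x,sB_x)\geqq e_h(y,B_y)=c.$$
Thus $N_x$ lies in $\fg_{\geqq h}(B_x)$ and in $\fg_{\geqq h}(sB_x)$ for every $s$. All these spaces are sums of root spaces for the Frobenius torus. Every positive root has its height lowered by some simple reflection, so their intersection lies in $\fg_{\geqq h+1}(B_x)$. This contradicts the definition of $h$. Hence $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
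Start with a generic point and choose any $\sigma$. A refinement which is non-critical at $\sigma$ gives an isolated point of $\cE$, where $\dim\cE\leqq r$. By Lemma \ref{dimension}, $\dim Z=|\cP|b$. Applying Lemma \ref{leaves} to one embedding of each $K_i$ in turn, we obtain a generic crystalline point.

Let $J\subseteq\cP$ be non-empty, and fix cocharacters $k_\tau$ for $\tau\notin J$. Let $\overline\Sigma_J$ be the Zariski closure of the generic crystalline points having these cocharacters. We show by induction that each of its irreducible components has dimension at least $|J|b$. For $|J|=1$ this is Theorem \ref{descent}.

Otherwise write $J$ as a disjoint union of non-empty sets $J_1$ and $J_2$. On a component $Y$ of $\overline\Sigma_J$, choose a generic crystalline point $x$ at which $\overline\Sigma_J$ is smooth. Using the cocharacters of $x$, form $\overline\Sigma_{J_1}$ and $\overline\Sigma_{J_2}$, and take components $Y_1$, $Y_2$ of them through $x$. Both lie in $Y$. By (C), every point of $Y_1\cap Y_2$ is de Rham with the cocharacters of $x$. So $x$ is an isolated point of this intersection, by (R). As $Y$ is smooth at $x$,
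$$\dim Y\geqq\dim Y_1+\dim Y_2\geqq|J|b.$$
For $J=\cP$ we conclude that $\overline\Sigma_{\cP}=Z$.
\end{proof}

\section{Finiteness of crystalline deformation rings}
In this section $p$ is odd. A crystalline lifting ring means the reduced $\cO$-flat quotient defined in \cite{Ki08}, for a Hodge type which need not be regular. Its generic fibre is regular. We call an irreducible component \emph{potentially diagonalizable} if one, and hence each, of its points of characteristic zero is so, in the sense of \cite[\S1.4]{BLGGT14}.

\subsection{crystalline curves in characteristic $p$}
We use the stack $\cY_n$ of \'etale $(\varphi,\Gamma)$-modules of rank $n$. For each Hodge type it has a closed substack which is a $p$-adic formal algebraic stack, flat and of finite type over $\cO$. The versal rings of this substack are the crystalline lifting rings \cite[4.8.10, 4.8.12]{EG23}. Let $\cY_n^{\mathrm{cr}}$ be the substack for the weights $\{0,1,\dots,n-1\}$ at every embedding.

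\begin{prop}\label{PD}
Let $n\geqq2$, and let $\varrho:G_K\to\GL_n(\F[[z]])$ be a point of some crystalline lifting ring. Then for some finite extension $K'/K$, the restriction $\varrho|_{G_{K'}}$ lies on a potentially diagonalizable component of the crystalline lifting ring with weights $\{0,1,\dots,n-1\}$.
\end{prop}
\begin{proof}
After enlarging $K$ we may assume that $\varrho$ is trivial modulo $z$, that $\zeta_p\in K$, and that $K(\zeta_{p^\infty})/K$ is totally ramified. Let $u$ be a uniformizer of the field of norms. For an $\F$-algebra $A$, an \'etale $(\varphi,\Gamma)$-module with coefficients in $A$ can be viewed as a module over $A((u))$. From now on $\varphi$ denotes the $A$-linear Frobenius $u\mapsto u^q$.

\emph{Step 1: a matrix for $\varrho$.} The special fibre of a crystalline stack is algebraic. So $\varrho$ comes from a $(\varphi,\Gamma)$-module over the principal ideal domain $\F[[z]]((u))$, with $u$-adically continuous $\Gamma$-action. Choose a basis in which the matrix $P_\varrho$ of $\varphi$ is $1$ modulo $z$. Then $\det P_\varrho$ is a unit of $\F[[z,u]]$.

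For a positive multiple $e$ of $q-1$, put $\mu_i:=e(2i-n-1)$ for $1\leqq i\leqq n$. Let $\mathcal{S}$ be the reduced closure of the double coset of $u^\mu$ under the positive loop group. Its points are the matrices $P$ such that $\det P$ is an integral unit and $\wedge^iP$ is divisible by $u^{\mu_1+\dots+\mu_i}$ for all $i$. Take $e$ so large that $P_\varrho\in\mathcal{S}(\F[[z]])$.

\emph{Step 2: a canonical action of $\Gamma$.} The argument is that of \cite{CL11} and \cite[\S4.5]{EG23}. Put $H:=e(n-1)$ and fix $N$ with $(q-1)N>2H$. Let $\mathcal{K}_N$ be the group of matrices congruent to $1$ modulo $u^N$.

Suppose that $P^{\pm1}$ have poles of order at most $H$ and that $P'\in\mathcal{K}_NP$. Then $g\mapsto P\varphi(g)P'^{-1}$ is a contraction of $\mathcal{K}_N$, so it has a unique fixed point. For $\gamma$ in a small enough open subgroup $\Gamma'\subseteq\Gamma$, independent of $P$, this applies to $P'=\gamma(P)$. We obtain a unique continuous action of $\Gamma'$ which commutes with $\varphi$ and has matrices in $\mathcal{K}_N$. By uniqueness, the resulting $(\varphi,\Gamma')$-module depends only on the coset $\mathcal{K}_NP$, up to canonical isomorphism.

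Shrink $\Gamma'$ so that the given action on the module of $\varrho$ has matrices in $\mathcal{K}_N$, and is therefore the canonical one. Let $K'$ be the corresponding field. From now on all stacks are taken for $K'$.

The scheme $X:=\mathcal{K}_N\backslash\mathcal{S}$ is a torsor over an affine Schubert variety, under a smooth connected group of finite type. So $X$ is irreducible, and it is normal by \cite{Fa03}. We have constructed a morphism $X\to\cY_n$, and $\varrho|_{G_{K'}}$ is an $\F[[z]]$-point of $X$ centered at the identity matrix $1$.

\emph{Step 3: ordinary points.} Let $c_i$ be the constant term of $u^{-\mu_1-\dots-\mu_i}\mathrm{tr}(\wedge^iP)$, and put $c_0:=1$. Call a point \emph{ordinary} if all $c_i$ are non-zero and the ratios $c_i/c_{i-1}$ are pairwise distinct. This is an open condition.

Work over the completed local ring of an ordinary closed point. The matrix $u^{-\mu_1}P$ is integral, and modulo $u$ it has rank one and trace $c_1$. By iteration, its eigenvector modulo $u$ lifts uniquely to a vector $v$ with $P\varphi(v)=c_1u^{\mu_1}v$. Frobenius acts on $u^{-\mu_1/(q-1)}v$ by $c_1$. By uniqueness, $\Gamma'$ fixes this vector. The quotient by $v$ satisfies the same conditions for $(\mu_2,\dots,\mu_n)$. By induction, the Galois representation is upper triangular, with unramified diagonal characters which are residually distinct.

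Consider the lifts which preserve a lift of this flag and whose $i$-th character is an unramified twist of $\chi_p^{n-i}$. As $\chi_p\equiv1$ modulo $p$ and the residual characters are distinct, they form a formally smooth quotient of the lifting ring. Its relative dimension is $n^2+[K':\Q_p]n(n-1)/2$ \cite[\S2.4.2]{CHT08}. Its points of characteristic zero are crystalline, so it is an irreducible component of the crystalline lifting ring. We call it the \emph{ordinary component}. We have just shown that the completed local ring of $X$ maps into it.

For $a\in\mathbb{A}^1$ put
$$P_2(a):=\begin{pmatrix}1+a^2u^{-e}&au^{-e}\\ a&1\end{pmatrix}.$$
This matrix has determinant $1$, and $P_2(0)=1$. For all but finitely many $a$ it is ordinary of type $(-e,e)$, with ratios $a^{\pm2}$. The map $a\mapsto\Sym^{n-1}P_2(a)$ is a morphism $\mathbb{A}^1\to X$ which respects the canonical actions. It sends $0$ to $1$, and it sends almost every $a$ to an ordinary point.

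Thus ordinary points are dense in $X$ and in $\mathbb{A}^1$. Both schemes are reduced, so our morphisms factor as $X\to\cY_n^{\mathrm{cr}}$ and $\mathbb{A}^1\to\cY_2^{\mathrm{cr}}$.

\emph{Step 4: following a component.} On each smooth chart $\mathrm{Spf}\,A$ of $\cY_n^{\mathrm{cr}}$, take the integral closure of $A$ in $A[1/p]$. This is the normalization of $A$, because $A[1/p]$ is regular. Since $A$ is excellent, it is finite over $A$ and commutes with smooth base change and completion. We obtain a finite morphism $\widetilde\cY_n\to\cY_n^{\mathrm{cr}}$. The construction is functorial, so $\Sym^{n-1}$ induces a morphism $\widetilde\cY_2\to\widetilde\cY_n$.

Let $\widetilde X\to X$ and $\widetilde{\mathbb{A}}\to\mathbb{A}^1$ be the pullbacks of $\widetilde\cY_n$ and $\widetilde\cY_2$. A geometric point of $\widetilde X$ is a pair $(x,\mathcal{C})$, where $\mathcal{C}$ is a component of the crystalline lifting ring at $x$, after an unramified extension of coefficients. The completed local ring at $(x,\mathcal{C})$ is finite over $\widehat\cO_{X,x}$, and its support is the preimage of $\mathcal{C}$. Since $X$ is normal, $\widehat\cO_{X,x}$ is a domain. Comparing dimensions gives the following criterion.
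\begin{itemize}
\item[($*$)] The point $(x,\mathcal{C})$ lies on an irreducible component of $\widetilde X$ which dominates $X$ if and only if $\mathrm{Spec}\,\widehat\cO_{X,x}$ maps into $\mathcal{C}$.
\end{itemize}

Choose an irreducible curve $\Delta\subseteq\widetilde{\mathbb{A}}$ containing infinitely many pairs made of an ordinary point and its ordinary component. The map $\Delta\to\widetilde X$ takes almost all of these to pairs of the same kind. By Step 3 and ($*$), their images lie on components of $\widetilde X$ which dominate $X$. So one such component contains the whole image of $\Delta$.

Now $\Delta$ is finite and surjective over $\mathbb{A}^1$, so it contains a point $(0,\mathcal{C}_0)$. Let $(1,\mathcal{C}_1)$ be its image. Every two-dimensional crystalline representation with weights $\{0,1\}$ is potentially diagonalizable \cite[Lemma 4.4.1]{GK14}. Since $\mathcal{C}_1$ contains $\Sym^{n-1}\mathcal{C}_0$, it is potentially diagonalizable too. By ($*$), $\mathrm{Spec}\,\widehat\cO_{X,1}$ maps into $\mathcal{C}_1$. Hence so does $\varrho|_{G_{K'}}$.
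\end{proof}

The conclusion of Proposition \ref{PD} persists when $K'$ is enlarged, because restriction maps a component into a component.

\subsection{global deformation rings}
We recall what we need from \cite{BLGGT14}. Let $F'$ be an imaginary CM field with $\zeta_p\notin F'$, and let $p>2(n+1)$. Let $\overline\varrho$ be a totally odd polarized mod $p$ representation of $G_{F'}$ of dimension $n$, absolutely irreducible on $G_{F'(\zeta_p)}$. Fix an algebraic lift of its multiplier.
\begin{itemize}
\item[(a)] $\overline\varrho$ becomes ordinarily automorphic over a CM extension of $F'$, which can be taken linearly disjoint from any given finite extension \cite[Proposition 3.3.1]{BLGGT14}.
\item[(b)] Suppose that $\overline\varrho$ is ordinarily automorphic. Take a finite set of places of $F'^+$ which split in $F'$, containing the places above $p$ and all ramified places. At each of them choose a component of characteristic zero of the local lifting ring. Above $p$, take instead a potentially diagonalizable component of a crystalline lifting ring of regular weight. Then the polarized deformation ring with these local conditions is finite over $\cO$. Indeed, \cite[Theorem 4.4.1]{BLGGT14} gives an automorphic lift on these components, and \cite[Theorem 2.3.2]{BLGGT14} then gives finiteness.
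\end{itemize}

\begin{proof}[Proof of Theorem \ref{finite}]
Put $n:=\dim G$. By (I) the Killing form $\kappa$ is non-degenerate modulo $p$, so $\fg$ is an equivariant direct summand of $\mathrm{End}(\fg)$. Hence the deformation ring of $\Ad\,\rb$ surjects onto $R_{\rb}$. In particular, $R_{\rb}$ is topologically generated by the traces of the adjoint representation.

Suppose that the quotient in the theorem is not finite. Then it has a non-constant point $\rho$ with values in $\F[[z]]$, and $\varrho:=\Ad\,\rho$ has a non-constant trace. Apply Proposition \ref{PD} to each $\varrho|_{G_{L_v}}$, obtaining fields $K'_v$.

Choose an imaginary CM extension $F'/F$ which is linearly disjoint from the field generated by $\zeta_p$ and the splitting field of $\rb$. Arrange that the finite places of $F'^+$ above $S$ split in $F'$, and that the completions of $F'$ above $v$ contain $K'_v$.

For a complex conjugation $c$, the pairing $\kappa(x,\varrho(c)y)$ is symmetric. So $\varrho|_{G_{F'}}$ is polarized and totally odd, with multiplier the quadratic character $\delta_{F'/F'^+}$. Lift this multiplier to $(\chi_p\omega^{-1})^{n-1}\delta_{F'/F'^+}$, where $\omega$ is the Teichm\"uller character. By (a) we may enlarge $F'$ so that the residual representation is ordinarily automorphic.

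Above $p$, the point $\varrho|_{G_{F'}}$ lies on potentially diagonalizable components of regular weight. Away from $p$ it lies on components of characteristic zero, since the lifting rings there are $\cO$-flat \cite[Theorem 2.5]{Sh18}. By (b), $\varrho|_{G_{F'}}$ is a point of a finite $\cO$-algebra. So it is conjugate to its reduction, and $\varrho$ has finite image. The traces of $\varrho$ are then algebraic over $\F$, and hence constant. This is a contradiction.
\end{proof}

\section{Zariski density for any totally real field}
Fix a cocharacter $\chi$ of $T$ with $\langle\mu,\chi\rangle\neq0$ for all $\mu\in M$, and put
$$p_0:=1+\max_{\mu\in M}|\langle\mu,\chi\rangle|.$$

\begin{lemma}\label{type}
Let $p>p_0$. Suppose that a representation $G_K\to G(\F)$ has a crystalline lift with regular Hodge--Tate cocharacters. Then it has a non-zero potentially crystalline lifting ring all of whose points of characteristic zero are generic.
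\end{lemma}
\begin{proof}
By Proposition \ref{review} (2), there is a generic crystalline lift with a refinement which is non-critical at every embedding. Let $\delta$ be its parameter. Fix an embedding $\sigma$. Let $\omega_\sigma$ be the Teichm\"uller part of $\sigma|_{\cO_K^\times}$, and extend $\sigma\omega_\sigma^{-1}$ to a character $\eta$ of $K^\times$ with $\eta(\pi)=1$.

Choose a dominant cocharacter $k$ which is divisible by a high power of $p$ and congruent to $-\chi$ modulo $q-1$. Then $\delta\cdot(k\circ\eta)$ is close to $\delta$. By Proposition \ref{review} (3), it is the parameter of a trianguline lift. Its smooth part restricts to $\theta_0:=\chi\circ\omega_\sigma$ on $\cO_K^\times$, and $\mu\circ\theta_0\neq1$ for all $\mu\in M$. By the proof of Lemma \ref{position}, this lift is potentially crystalline of inertial type $\theta_0$.

The set $M$ contains the roots and their non-zero differences, so the centralizer of $\theta_0$ in $G$ is $T$. Hence every potentially crystalline lift with this inertial type and these Hodge--Tate cocharacters is generic.
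\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $d:=[F:\Q]$ and $h^i:=\dim\HH^i(G_{F,S},\Ad\,\rb)$. Since $\rb$ is odd and $h^0=0$, the global Euler characteristic formula gives $h^1-h^2=db$. So every irreducible component of $\mathrm{Spec}\,R_{\rb}$ has dimension at least $1+db$. The irreducible components of $\cX_{\rb}$ come from those of characteristic zero \cite{Con99}, and have dimension at least $db$.

Let $R^{\mathrm{loc}}$ be the completed tensor product of the lifting rings at the places above $p$, and let $\fX$ be its generic fibre. A representative of the universal deformation gives maps $R^{\mathrm{loc}}\to R_{\rb}$ and $\cX_{\rb}\to\fX$.

(1) Near a generic point, the de Rham points with the same Hodge--Tate cocharacters are potentially crystalline of one inertial type. By Theorem \ref{finite} there are only finitely many of them. So every irreducible component $Z$ of $\cX_{\rb}$ satisfies (R). By Theorem \ref{local}, if $Z$ contains a generic point, then $Z\subseteq\overline{\cX}_{\rb,\mathrm{cris}}$ and $\dim Z=db$. This proves (1).

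(2) The condition is clearly necessary. Conversely, let $R^{\mathrm{loc}}/I$ be the completed tensor product of the rings given by Lemma \ref{type}. Put $l:=\sum_{v|p}([F_v:\Q_p]+1)\dim G$. By Proposition \ref{review} (2),
$$\dim R^{\mathrm{loc}}/I=1+l-db.$$

By (I) we have $\HH^0(G_F,(\Ad\,\rb)(1))=0$. So the global $\HH^2$ surjects onto the sum of the local groups $\HH^2$ above $p$. The usual obstruction argument (\cite[\S4.1]{Ki07}, \cite[\S4]{BG19}) then presents $R_{\rb}$ as a power series ring over $R^{\mathrm{loc}}$ in some number $g$ of variables, modulo at most $g+l-(h^1-h^2)$ relations. Therefore $\dim R_{\rb}/IR_{\rb}\geqq1$.

This ring is finite over $\cO$ by Theorem \ref{finite}, so it has a point of characteristic zero. That point is generic. By the proof of (1), any component through it lies in $\overline{\cX}_{\rb,\mathrm{cris}}$.

(3) Now $R^{\mathrm{loc}}$ is regular of dimension $1+l$, and $I$ has height $db$. Let $\mathfrak{p}$ be a minimal prime of $R_{\rb}$. Serre's inequality for intersections in a regular local ring \cite[Chapter V]{Se00} gives
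$$\dim R_{\rb}/(\mathfrak{p}+IR_{\rb})\geqq\dim R_{\rb}/\mathfrak{p}-db\geqq1.$$
This quotient is again finite over $\cO$, so it has a point of characteristic zero, which is generic. Thus every irreducible component of $\cX_{\rb}$ contains a generic point, and $\overline{\cX}_{\rb,\mathrm{cris}}=\cX_{\rb}$.
\end{proof}

\end{document}
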